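\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathcal H}
\newcommand{\vv}{\mathcal V}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\NUE}{NUE}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{A dichotomy for the dimension of nonergodic directions in genus $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Masur, the nonergodic directions of a translation surface form a set of Hausdorff dimension at most $1/2$. We show that on every translation surface of genus $2$ this dimension is either $0$ or $1/2$. The value is decided by a series of P\'erez-Marco type, which measures how well the surface is approximated by Veech surfaces. In particular it is $1/2$ for every surface of genus $2$ with algebraic periods that is not a Veech surface.
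\end{abstract}

\section{Introduction}
Let $X=(X,\omega)$ be a translation surface. Each direction determines a straight line flow preserving area, and all but countably many of these flows are minimal. Write $\NE(X)$ for the set of directions in which area is not ergodic, and $\NUE(X)\supset\NE(X)$ for the set in which the flow is not uniquely ergodic. Masur (\cite{M2}) proved that $\NUE(X)$ has Hausdorff dimension at most $1/2$. On a Veech surface it is countable.

The best understood examples consist of two square tori glued along a slit of irrational length $\alpha$, parallel to a side. Cheung (\cite{Ch}) showed that the dimension is $1/2$ for Diophantine $\alpha$. Boshernitzan, in an appendix to that paper, showed that it is $0$ for a residual set of $\alpha$. Cheung, Hubert and Masur (\cite{CHM}) then proved that it is $1/2$ if the continued fraction denominators $q_k$ of $\alpha$ satisfy the P\'erez-Marco condition
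\begin{equation}\label{eq:PM}
 \sum_k\frac{\log\log q_{k+1}}{q_k}<\infty,
\end{equation}
and $0$ otherwise. Wei (\cite{W1}) extended this to slits in any direction; see that paper also for Huang's work on the dimension $0$ case.

For the other surfaces of genus $2$, Cheung and Masur (\cite{CM}) proved that $\NE(X)$ is uncountable unless $X$ is a Veech surface. The dimension of $\NUE(X)$ is known to be $1/2$ for almost every surface in the strata $\hh(2)$ (\cite{AC}) and $\hh(1,1)$ (\cite{ChaM}; for $\NE(X)$ see \cite{W2}). It is also $1/2$ for the non-Veech eigenforms of nonsquare discriminant (\cite{WY}). Chaika and Masur (\cite{ChaM}, Question~1.8) asked whether any translation surface gives a value other than $0$ and $1/2$.

We answer this question in genus $2$ by computing the dimension for every surface. In $\hh(2)$, let $\vv_N$ be the set of eigenforms of discriminant $D\le N^2$. These are Veech surfaces (\cite{Ca}, \cite{Mc1}). In $\hh(1,1)$, let $\vv_N$ be the set of linear images of square-tiled surfaces with at most $N$ squares. For $X,Y$ in one stratum put
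$$d(X,Y)=\inf_f\,\sup\|Df-I\|,$$
where $f:X\to Y$ runs over the piecewise affine homeomorphisms taking zeroes to zeroes. Near a given $X$ this is comparable to the distance in period coordinates. Let
$$\eps_X(N)=\min\bigl(1/100,\ d(X,\vv_N)\bigr).$$

\begin{theorem}\label{thm:main}
Let $X$ be \emph{any} surface in $\hh(2)$ or $\hh(1,1)$ that is not a Veech surface. If
\begin{equation}\label{eq:main}
 \sum_{N=1}^\infty\frac{\log\log(1/\eps_X(N))}{N^2}<\infty,
\end{equation}
then $\NE(X)$ and $\NUE(X)$ have Hausdorff dimension $1/2$. Otherwise both have Hausdorff dimension $0$.
\end{theorem}

Condition (\ref{eq:main}) is often easy to check. Write $(x,y)\times(x',y')=xy'-x'y$. Call a pair of integral relative homology classes $\gamma,\gamma'$ \emph{admissible} if $X\in\hh(1,1)$, or if $X\in\hh(2)$ and $\gamma\cdot\gamma'=0$. Its \emph{cross product} is $\hol(\gamma)\times\hol(\gamma')$.

\begin{corollary}\label{cor:main}
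Let $X$ have genus $2$ and not be a Veech surface. If the ratio of the cross products of two admissible pairs is an irrational number satisfying (\ref{eq:PM}), then $\NE(X)$ has dimension $1/2$. This holds whenever the periods of $X$ are algebraic. On the other hand, $\NUE(X)$ has dimension $0$ for a residual set of $X$ in each stratum.
\end{corollary}

The corollary contains the almost everywhere results in genus $2$. It also contains the theorem of \cite{WY}, since the two tori of a splitting of such an eigenform have quadratic irrational area ratio. Our methods are special to genus $2$, and we do not settle the question of Chaika and Masur in higher genus.

Several ideas below come from earlier work. The twist operation, and the use of several twists to detect rationality, are from \cite{CM}. Trees of slits and Liouville directions are used as in \cite{Ch} and \cite{CHM}. The divisibility arguments of Section~\ref{Lower} resemble those of \cite{Mc2}, and the repulsion from closed orbits in Section~\ref{Many} is in the spirit of \cite{EMM}. The Hodge norm argument in Section~\ref{Zero} follows Forni (\cite{F}) and Trevi\~no (\cite{T}).

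\section{Marked Splittings in $\hh(2)$ and $\hh(1,1)$}
We first record some properties of $d$ and $\vv_N$. For small values, $d$ is symmetric and satisfies the triangle inequality up to a factor $2$. The set $\vv_N$ is invariant under $\GL_2^+(\R)$, and
\begin{equation}\label{eq:lip}
 d(gX,gY)\le\|g\|\,\|g^{-1}\|\,d(X,Y).
\end{equation}
We assume from now on that $X$ has area one.

Let $Y\in\hh(2)$ have area one, and let $\pi$ be the symplectic projection of $H^1(Y;\R)$ onto the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. Then $Y$ is an eigenform when some operator $r\pi+\lambda$, with $r>0$ and $\lambda\in\R$, is integral. Equivalently,
\begin{equation}\label{eq:eigen}
 r\,\hol(\gamma)\times\hol(\gamma')+\lambda\,\gamma\cdot\gamma'\in\Z
 \quad\text{for all }\gamma,\gamma'\in H_1(Y;\Z).
\end{equation}
The least such $r$ is $\sqrt D$. So in both strata, each $Y\in\vv_N$ has a number $r\le N$ such that
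\begin{equation}\label{eq:quantum}
 \hol(\gamma)\times\hol(\gamma')\in\frac{\area(Y)}{r}\,\Z
 \quad\text{for all admissible pairs.}
\end{equation}

A \emph{splitting} $(L_1,L_2,w)$ presents $X$ as two tori $T_i=\R^2/L_i$ glued along slits with holonomy $w$. In $\hh(1,1)$ both slits are embedded. In $\hh(2)$ the vector $w$ is primitive in $L_2$, and the slit torus $T_2$ is a cylinder. We use the criterion of Masur and Smillie (\cite{MS}) in the form of \cite{CM}, Theorem~2.1.

\begin{theorem}\label{thm:MS}
Suppose that the slits $w^n$ of a sequence of splittings of $X$ have directions tending to $\theta$, and that their components perpendicular to $\theta$ are nonzero and tend to $0$. If the areas of the tori are bounded below and $\sum\area(T_1^n\,\Delta\,T_1^{n+1})<\infty$, then $\theta\in\NE(X)$.
\end{theorem}

\begin{definition}
A \emph{marked splitting} $\sigma$ is a splitting together with a primitive $v\in L_1$ such that $0<w\times v<\area(T_1)$. Its \emph{weight} is $\delta=(w\times v)/\area(X)$. Its \emph{frame} is the linear map $g_\sigma$ taking $w,v$ to $(1,0),(0,1)$, and $X_\sigma=g_\sigma X$. In $\hh(1,1)$ its \emph{clearance} is the largest $\mu\le1/2$ such that
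$$\max(|y|,\ |x|-1)\ge\mu\quad\text{for all nonzero }(x,y)\in g_\sigma L_2.$$
In $\hh(2)$ we put $\mu=1/2$.
\end{definition}

The clearance is positive because the slit is embedded. The torus $T_1$ is the union of a parallelogram spanned by $w,v$ and a cylinder with core $v$, which we call the \emph{cylinder} of $\sigma$. We usually compute in the frame, where the tori have areas $a,b$ with $a+b=1/\delta$.

\emph{Conventions.} Until Section~\ref{Zero}, both tori of every splitting occupy at least a fixed fraction $a_0$ of the area, and all weights are small in terms of $a_0$. Thus $a$ and $b$ are large and comparable to $1/\delta$. The letters $C,c$ denote positive constants that depend only on $a_0$ and may change from line to line. In a hypothesis such as $\eps\le\delta^C$, the constant is taken sufficiently large.

\begin{lemma}\label{lem:normal}
In the frame of $\sigma$ there is a primitive $z=(x,y)\in L_2$ with $|x|\le2$, such that $\mu\le y\le b-\mu$ in $\hh(1,1)$ and $y=b$ in $\hh(2)$.
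\end{lemma}
\begin{proof}
In $\hh(2)$, complete $w$ to a basis. In $\hh(1,1)$, Minkowski's theorem gives a primitive $(x,y)$ with $|x|\le2$ and $0\le y\le b/2$. If $y<\mu$ then $|x|\ge1+\mu$. In that case complete it to a basis by $(x',y')$ with $|x'|\le1$ and $y'>0$. Then $b-\mu\le|x|y'\le b+\mu$, so $(x',y')$ is as required.
\end{proof}

Choose $v^*\in L_1$ and $z^*\in L_2$ with $v^*\times v=a$ and $z^*\times z=b$. In $\hh(2)$ take $z^*=w$. Then $X_\sigma$ is the union of the parallelograms spanned by
$$(w,v),\quad(v^*-w,v),\quad(w,z),\quad(z^*-w,z),$$
the last being absent in $\hh(2)$. This is the normal form of \cite{CM}. The areas of these parallelograms are at least $\mu$, and their sides can be taken shorter than $(\delta\mu)^{-C}$.

Cutting them into triangles gives the following \emph{stability} property, for $\eps\le(\delta\mu)^C$. Changing the vectors by at most $\eps$ produces a surface within distance $\eps(\delta\mu)^{-C}$ of $X_\sigma$. Conversely, a surface within distance $\eps$ of $X_\sigma$ has the same triangulation. It therefore has a corresponding marked splitting, whose vectors have changed by at most $\eps(\delta\mu)^{-C}$.

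Here is the plan of the proof. Changing the slit of a marked splitting of weight $\delta$ can be done with an exchange of area of order $\delta$. So to apply Theorem~\ref{thm:MS} we must make the weights decrease. Section~\ref{Lower} shows that the weight can be halved unless $X_\sigma$ is very close to $\vv_N$, where $N=10/\delta$. Section~\ref{Many} gives two ways of producing many marked splittings from one. The second works near $\vv_N$. It keeps the weight essentially fixed, and it escapes from $\vv_N$ in about $\log\log(1/\eps_X(N))$ steps. Summing the areas exchanged over dyadic $N$ gives the series (\ref{eq:main}). Section~\ref{Tree} assembles these steps into a tree, and Section~\ref{Zero} treats the divergent case.

\section{Moves Between Marked Splittings}
Two marked splittings differ by a \emph{move} if they have the same pair of tori or the same cylinder. In the first case only the marking changes and no area is exchanged. In $\hh(1,1)$ we allow the new $v$ to lie in $L_2$, with the labels switched. In the second case both $T_1$ and $T_1'$ contain the cylinder, so
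\begin{equation}\label{eq:area}
 \area(T_1\,\Delta\,T_1')\le\delta+\delta'.
\end{equation}
Moves of the second kind come from the following statement, which is Lemma~3.1 of \cite{CM} written in the frame.

\begin{lemma}\label{lem:twist}
Let $z=(x,y)\in L_2$ be primitive with $0<y\le b$, and let $k$ be an integer with $-1<kx<y$. Twisting the slit $k$ times about the curve with holonomy $v+z$ gives a marked splitting with the same cylinder. The vectors $v,z$ are unchanged, and $k(v+z)$ is added to each of $w,v^*,z^*$.
\end{lemma}

We call this a \emph{twist along $z$}. Write $w_k,v_k^*,z_k^*$ for the new vectors. Then $w_k\times v=1+kx$ and $w_k\times z=y-kx$. The direction of $w_k$ in the two new tori is recorded by
$$\alpha_k=\frac{w_k\times v_k^*}{w_k\times v},\qquad
  \beta_k=\frac{w_k\times z_k^*}{w_k\times z}.$$
Expanding the cross products gives
\begin{equation}\label{eq:slopes}
 \alpha_k=\alpha_0-\frac{k(a-1)(1+y)}{1+kx},\qquad
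 \beta_k=\beta_0-\frac{k(b-y)(1+y)}{y(y-kx)}.
\end{equation}

Say that $\sigma'$ is \emph{$B$-close} to $\sigma$ if $g_{\sigma'}g_\sigma^{-1}$ and its inverse have norm at most $B$, and $\sigma'$ has clearance at least $1/B$.

\begin{lemma}\label{lem:close}
Let $\sigma$ have weight and clearance at least $1/B$, and let $\sigma'$ be obtained by a change of marking or by a twist. In the frame of $\sigma$, suppose that $|v'|\le B$ and $w'\times v'\ge1/B$. For a twist, suppose also that $|z|,|k|\le B$ and $w'\times z\ge1/B$. Then $\sigma'$ is $B^C$-close to $\sigma$.
\end{lemma}
\begin{proof}
Only the clearance in $\hh(1,1)$ needs proof. For a change of marking, note that in the old frame the nonzero vectors of both lattices have distance at least $1/B$ from the segment $[-w,w]$.

For a twist, suppose a nonzero $e\in L_2'$ lies within $\eps\le B^{-C}$ of $tw'$, where $0\le t\le1$. Since $w'\times z\ge1/B$, the vector $e$ is not a multiple of $z$. So $e\times z$ is a nonzero multiple of the covolume $b'$ of $L_2'$. As $w'\times z\le b'$, this forces $e\times z=b'$ and $1-t\le\eps B^C$. Hence $e=z_k^*+jz$ for an integer $j$. Then $z^*+jz-w=e-w'$ has length at most $\eps B^C$, contrary to the clearance of $\sigma$.
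\end{proof}

We use this lemma without further mention. For example, a weight that is too small can be \emph{raised} into any larger interval $[\delta'/2,\delta']$, by replacing $v$ with a suitable $v^*+jv$.

\begin{lemma}\label{lem:turn}
Every $\sigma$ admits a twist with $k=\pm1$ along a vector $(x,y)$ with $|x|\le3$ and $\mu\le y\le b$, such that after raising the weight if necessary, the result is $(\delta\mu)^{-C}$-close to $\sigma$ and has weight in $[\delta/2,4\delta]$. The new slit satisfies $|w\times w'|\ge1$ in the frame of $\sigma$.
\end{lemma}
\begin{proof}
Take $z$ from Lemma~\ref{lem:normal}. If $y\ge4$, choose $k$ with $kx\ge0$. If $|x|\le1-\mu/b$, choose $k$ with $kx\le0$. In the remaining case complete $z$ to a basis by $z'=(x',y')$ with
$$xx'<0,\qquad 1\le|x'|\le3,\qquad |x|y'+|x'|y=b.$$
Then $(b-12)/2\le y'\le b$, and we twist along $z'$ with $kx'>0$. In every case the twisted slit has cross product in $[\mu/b,4]$ with $v$, and at least $\mu$ with the twisting vector.
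\end{proof}

\section{Lowering the Weight}\label{Lower}
A sequence of moves starting at weight $\delta$ is \emph{cheap} if it has a bounded number of moves and all its weights are at most $C\delta^{1/20}$. By (\ref{eq:area}) it exchanges area at most $C\delta^{1/20}$.

On a surface tiled by $N$ squares no weight is less than $1/N$. We begin by showing that the weight can be lowered until this bound is nearly reached.

\begin{lemma}\label{lem:tiled}
Suppose the relative periods of $Y\in\hh(1,1)$ generate a lattice of covolume $\area(Y)/N$. Let $\sigma$ be a marked splitting of weight $\delta$, where $N>4/\delta$ and $N$ is at most a fixed power of $1/\delta$. Then a cheap sequence, all of whose terms are $N^C$-close to $\sigma$, leads to weight at most $\delta/2$.
\end{lemma}
\begin{proof}
Suppose not. Every clearance on $Y$ is at least $1/N$, and all the vectors and integers chosen below can be taken of size at most $N^C$ in the frame. So closeness will be automatic.

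Scale $Y$ to have area $N$. Let $n$ be the covolume of $\Lambda=L_1+L_2$, which is also the order of $w$ modulo $\Lambda$. Put $\kappa_i=[\Lambda:L_i]$ and $\Delta=w\times v=\delta N$. We must show that $\Delta\le4$.

Two facts hold for $\sigma$, and for the marked splittings of the same weight that replace it below.
\begin{enumerate}
\item[(i)] $w\times L_1=\Delta\Z$. Otherwise a change of marking halves the weight. So we may take $v^*$ parallel to $w$.
\item[(ii)] The primitive vector $z\in L_2$ in the direction of $v$ has $w\times z\le n\kappa_2$. Indeed, in the frame Minkowski's theorem gives a primitive $(x,y)\in L_2$ with $|x|<1$ and $0<y\le b$. If $x\ne0$, twist with $kx<0$ and $|k|$ maximal. This multiplies the weight by at most $\min(|x|,1-|x|)\le1/2$.
\end{enumerate}

\emph{We may assume $v\times L_2=n\Z$.} Let the cross products of vectors of $L_1$ with vectors of $L_2$ generate $Qn\Z$. The matrix of cross products of two bases, divided by $Qn$, has coprime entries and determinant $\pm\kappa_1\kappa_2/Q^2$. By the Chinese remainder theorem, replacing $v$ with some $v+jv^*$ achieves $v\times L_2=Qn\Z$. This keeps the weight.

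Now twist once along the vector $z$ of (ii). The weight and the $\kappa_i$ are unchanged, and the new lattices are $\langle v,v^*+z\rangle$ and $\langle z,z^*+v\rangle$. We have
$$v\times(z^*+v)=\pm Qn,\qquad
 (v^*+z)\times(z^*+v)=v^*\times z^*+n(\kappa_1-\kappa_2).$$
A prime $p$ dividing the new value of $Q$ therefore divides $Q$ and $\kappa_1-\kappa_2$. Since $Q^2$ divides $\kappa_1\kappa_2$, it divides both $\kappa_i$. Then $pn$ divides every cross product in $\Lambda$, which is absurd. So the new value of $Q$ is $1$, and a second change of marking proves the claim.

We can now identify $\Lambda$ with $\Z^2$ so that the cross product is $n$ times the determinant, and
$$v=(0,1),\quad L_1=\langle v,(\kappa_1,0)\rangle,\quad
 L_2=\langle\kappa_2v,(1,\tau)\rangle,\quad w=(\Delta,\Psi)/n.$$
Here $\gcd(\Delta,\Psi,n)=1$, both groups $\Lambda/L_i$ are cyclic, and $\Delta\le n$ by (ii).

\emph{Case 1: $\kappa_1+\kappa_2\ge\delta^{-1/10}$.} The cross products of $w$ with the vectors $(1,y)\in L_2$ fill a coset of $\kappa_2\Delta\Z$. So some $z=\pm(1,y)\in L_2$ has $n\kappa_2/4\le w\times z\le n\kappa_2$. Let $t=\pm(v+z)$ have first coordinate $1$. For $1\le k<\kappa_2/4$, Lemma~\ref{lem:twist} gives a splitting with slit and first lattice
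$$w+kt=(\Delta_k,\Psi_k)/n,\qquad \langle v,(\kappa_1+k,0)\rangle,$$
where $\Delta_k=\Delta+kn$. It has a marking of weight $G_k/N$, where
$$G_k=\gcd(\Delta_k,(\kappa_1+k)\Psi_k).$$

Let $p$ be a prime dividing $G_k$. If $p\mid\kappa_1+k$ then $p\mid n\kappa_1-\Delta$. If $p\mid\Psi_k$ then $p$ divides $(w+kt)\times t=w\times t$. So $p$ divides the positive integer $M=(n\kappa_1-\Delta)|w\times t|\le N^2$.

Moreover, $p\mid G_k$ for at most one class of $k$ modulo $p$. If $p\nmid n$, this follows from $p\mid\Delta+kn$. If $p\mid n$, then $p$ cannot divide both $\Delta_k$ and $\Psi_k$, so $p\mid\kappa_1+k$. By inclusion and exclusion, at least $J\varphi(M)/M-2^{\nu(M)}$ integers $k\in[1,J]$ avoid all these classes. Here $\varphi$ is Euler's function and $\nu(M)$ is the number of prime factors. So $G_k=1$ for some $k\le N^{o(1)}$, and in particular for some $k\le\delta^{-1/20}$.

This twist has weight $\delta+k/(\kappa_1+\kappa_2)$, so it is cheap. It leads to weight $1/N$, and hence $\Delta=1$.

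\emph{Case 2: $\kappa_1+\kappa_2<\delta^{-1/10}$.} Put $\kappa=\kappa_1\kappa_2$ and $w\times\Lambda=G\Z$. Then $\gcd(G,n)=1$. Since $\Lambda/L_1$ maps onto $G\Z/\Delta\Z$, we have $\Delta=Ge$ with $e\mid\kappa_1$. We use the following elementary fact: for integers $p\ne0,q,r$, some $k\in[0,|p|)$ satisfies $\gcd(p,q+kr)=\gcd(p,q,r)$.

Apply it in a basis of $\Lambda$ with one vector parallel to $w$. It shows that every class of order $\kappa$ in $\Lambda/\kappa\Lambda$ contains a primitive $f$ with $0<w\times f\le\kappa G$. Let $e_i$ be the order of $f$ modulo $L_i$. Mark the splitting by $e_1f$ and twist $k$ times along $e_2f$. These moves are allowed for every $k$ and are cheap, because $e_i(w\times f)/N\le\delta^{7/10}$.

Choose $u\in L_1$ with $u\times e_1f=n\kappa_1$. The cross products of the new first lattice with the new slit are generated by
$$e_1\,w\times f\quad\text{and}\quad
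 u\times w+k(e_1+e_2)(n\kappa_1/e_1-w\times f).$$
For $k=0$ they generate $\Delta\Z$. As the weight cannot be halved, the elementary fact gives
\begin{equation}\label{eq:divides}
 \Delta\mid(e_1+e_2)(n\kappa_1/e_1-w\times f).
\end{equation}

The group $\Lambda/\kappa\Lambda$ maps onto the product of cyclic groups $\Lambda/L_1\times\Lambda/L_2$. Working prime by prime, we find a basis $f_1,f_2$ that maps to generators of the two factors. The classes $f_1+f_2$, $f_1$, $f_2$ have $(e_1,e_2)=(\kappa_1,\kappa_2)$, $(\kappa_1,1)$, $(1,\kappa_2)$. Reducing (\ref{eq:divides}) modulo $G$, we see that $G$ divides
$$\kappa_1+\kappa_2,\qquad\kappa_1+1,\qquad\kappa_1(\kappa_2+1).$$
Hence $G\mid2$. Subtracting (\ref{eq:divides}) for the classes $\pm f_1$ gives $\Delta\mid2(\kappa_1+1)\,w\times f_1$. Since $w\times f_1$ generates $G\Z/\Delta\Z$ and $e\mid\kappa_1$, we get $e\mid2$. Thus $\Delta\le4$.
\end{proof}

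\begin{lemma}\label{lem:lower}
Let $\sigma$ have weight $\delta\ge1/P$ and clearance $\mu\ge1/P$, and suppose $d(X_\sigma,\vv_{5/\delta})\ge1/P$. Then a cheap sequence leads to a marked splitting that is $P^C$-close to $\sigma$ and has weight at most $4\delta/5$.
\end{lemma}
\begin{proof}
Let $E=P^A$, where $A$ is a large constant. Suppose that no cheap sequence reaches weight at most $4\delta/5$ at a marked splitting $E^C$-close to $\sigma$. Call a quantity \emph{negligible} if it is at most $P^C/E$ with $C$ independent of $A$, and write $\approx$ for equality up to a negligible error. A number is \emph{nearly rational} if it is $\approx$ a fraction with numerator and denominator at most $\delta^{-C}$ in absolute value. We work in the frame of $\sigma$.

\emph{Slits are nearly rational.} Consider a splitting with slit $w'$, reached by at most three moves that are cheap and $P^C$-close to $\sigma$. Let $e,e^*$ be a basis of its first lattice, or of either lattice in $\hh(1,1)$, with lengths at most $P^C$. Assume that $W=w'\times e\ge1/2$, and that $W$ and $|w'\times e^*|$ are at most $\delta^{-C}$. By Dirichlet's theorem there is a primitive vector $qe^*-pe$, with $1\le q\le2W$, whose cross product with $w'$ is at most $1/2$ in absolute value. This cross product must be less than $1/E$ in absolute value, since otherwise the vector gives a marking of the excluded kind. So
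\begin{equation}\label{eq:nearly}
 (w'\times e^*)/(w'\times e)\text{ is nearly rational.}
\end{equation}
If $W\approx1$, the same argument with $q=1$ shows that this ratio is $\approx$ an integer. In particular we may take $v^*\approx(a,0)$.

\emph{$L_2$ has a primitive vector $\approx(0,m)$ with $\mu\le m\le b$.} No primitive $(x,y)\in L_2$ satisfies
\begin{equation}\label{eq:box}
 1/E\le|x|\le1-1/E,\qquad0<y\le b.
\end{equation}
For otherwise we twist along it, taking $kx\le-1/4$ with $|k|$ minimal, and the weight is multiplied by a number in $[1/E,3/4]$. In $\hh(2)$ this proves the claim with $m=b$.

In $\hh(1,1)$, Minkowski's theorem and the clearance give a primitive $z=(x,y)$ with $|x|<1$ and $\mu\le y\le b$. We are done unless $|x|>1-1/E$. In that case complete $z$ to a basis by $z'=(x',y')$ with
$$xx'\le0,\qquad|x'|<|x|,\qquad|x|y'+|x'|y=b.$$
If $|x'|<b/(\mu E)$ then $z'\approx(0,b)$. Otherwise $0<y'\le b$, so $|x'|>1-1/E$ because (\ref{eq:box}) fails. Then $z+z'\approx(0,b)$, and the claim is proved.

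The markings $v_j=v+jv^*$, $j=0,1,2$, all have weight $\approx\delta$, and the claim applies to each. So there are primitive vectors $z_j\in L_2$ with
$$z_j\approx m_jv_j,\qquad P^{-C}\le m_j\le b.$$

\emph{Case 1: $X\in\hh(2)$.} Here $z_0\approx(0,b)$, and $z_1\approx(ab,b)$ lies in $z_0+\Z w$. So $ab$ is $\approx$ an integer. Twisting once along $z_0$ and using (\ref{eq:slopes}), we see that the same is true of $(a-1)(1+b)$. Hence there are $\bar a\approx a$ and $\bar b\approx b$ such that $\bar a\bar b$ and $\bar a-\bar b$ are integers. Consider the surface with slit $(1,0)$ and lattices $\bar a\Z\times\Z$ and $\Z\times\bar b\Z$. After scaling, it satisfies (\ref{eq:eigen}) with $r=\bar a+\bar b\approx1/\delta$ and $\lambda=-\bar b$. So it lies in $\vv_{5/\delta}$. Its distance from $X_\sigma$ is negligible, which is a contradiction if $A$ is large.

In $\hh(1,1)$ we show that both lattices have nearly rational bases.

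\emph{Case 2: $X\in\hh(1,1)$ and some $m_j\ge a^{1/10}$.} Change the marking so that $j=0$, and put $m=m_0$ and $\rho=b/m$. Complete $z_0$ to a basis by a vector $\approx(\rho,\tau)$ with $0\le\tau\le m$. There is a primitive $z=(x,y)\in L_2$ with
$$|x|\approx\rho,\qquad b/9\le y\le b-\mu/3.$$
If $\rho\ge4$, add a multiple of $z_0$ to the second basis vector. If $\rho<4$, take $y\approx\max(\tau,m-\tau)$. Then $b-y\approx(\rho-1)m+\min(\tau,m-\tau)$, and the clearance gives the bound.

Since $1\le\rho\le C\delta^{-9/10}$, the twists along $z$ with $|k|=1,2$ and $kx>0$ are allowed and cheap. Index their slopes by $|k|$, and take $\beta_0\in[0,1)$. By (\ref{eq:nearly}), the numbers $\alpha_k,\beta_k$ are nearly rational for $k=0,1,2$. By (\ref{eq:slopes}), the differences $\alpha_1-\alpha_0$ and $\beta_1-\beta_0$ are at least $P^{-C}$ in absolute value, and
$$\frac{\alpha_2-\alpha_0}{\alpha_1-\alpha_0}=1+\frac1{1+2|x|},\qquad
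 \frac{\beta_2-\beta_0}{\beta_1-\beta_0}=1+\frac y{y-2|x|}.$$
So $x$ and $y$ are nearly rational, and by (\ref{eq:slopes}) so are $a$ and $b$. This accounts for $z$, $v^*=(a,\alpha_0)$ and $z^*=(b/y)w+\beta_0z$.

\emph{Case 3: $X\in\hh(1,1)$ and all $m_j<a^{1/10}$.} For $i<j$ the numbers
$$n_{ij}=|z_i\times z_j|/b\approx(j-i)m_im_ja/b$$
are positive integers, at most $Ca^{1/5}$. Put $q=2n_{12}$ and $h=n_{01}n_{02}$. The vector $\tilde z=n_{02}z_1-qz_0$ satisfies $\tilde z\approx qm_0v^*$, and $\langle z_0,\tilde z\rangle$ has index $h$ in $L_2$. Let $l=1+hq\le Ca^{3/5}$ and
$$v'=lv+hqv^*,\qquad z'=lz_0+h\tilde z\approx m_0v'.$$
Then $v'$ is primitive in $L_1$. Also $z'$ is primitive in $L_2$: it is congruent to $z_0$ modulo $hL_2$, and $z_0,\tilde z$ is a basis modulo every prime not dividing $h$.

Twist once along $z_0$ with the marking $v$, and, separately, once along $z'$ with the marking $v'$. Both are allowed and cheap. By (\ref{eq:slopes}) and (\ref{eq:nearly}), the numbers
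$$(a-1)(1+m_0)\quad\text{and}\quad(a/l-1)(1+m_0)$$
are nearly rational. Hence so are $m_0$ and $a$, and with them $v^*$, $z_0$, $\tilde z$ and a basis of $L_2$.

In Cases 2 and 3, stability now gives a surface $Y$ at negligible distance from $X_\sigma$, tiled by $N\le\delta^{-C}$ parallelograms. Take $N$ minimal. By hypothesis $N>5/\delta$, so Lemma~\ref{lem:tiled} gives a cheap sequence on $Y$ that halves the weight. Its terms are $\delta^{-C}$-close to the first. By stability and (\ref{eq:lip}) they all persist on $X_\sigma$, and consecutive terms still share their tori or their cylinder. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $K$ be a constant, $P\ge1/\delta$ and $N=10/\delta$. Suppose $\sigma$ has weight in $[\delta/K,K\delta]$ and clearance at least $1/P$, and that $d(X_\sigma,\vv_N)\ge1/P$. Then there is a marked splitting, $P^C$-close to $\sigma$, with weight in $[\delta/4,\delta/2]$ and exchange of area at most $C\delta^{1/20}$. Here $C$ also depends on $K$.
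\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:lower} as long as the weight exceeds $\delta/2$. This happens a bounded number of times. By (\ref{eq:lip}) the hypotheses persist, with $P$ replaced by a fixed power. Then raise the weight if necessary.
\end{proof}

\section{Producing Many Splittings}\label{Many}
The first construction changes only the marking. In $\hh(1,1)$, call $\sigma$ \emph{$R$-degenerate} if in its frame $L_2$ has a nonzero vector with $|x|\le1.1$ and $|y|\le R^{-1/2}$. In $\hh(2)$ no marked splitting is degenerate.

\begin{lemma}\label{lem:shear}
Let $R\ge\delta^{-2}$. There is a set $S$ of measure at least $R/2$, contained in $[R,2R]$ or $[-2R,-R]$, with the following property. For each $s\in S$ there is a primitive $(x_s,y_s)\in L_1$ with
$$c\le y_s\le C,\qquad|x_s/y_s-s|\le C/\delta$$
in the frame of $\sigma$. The marked splitting $\sigma_s$ that it defines has clearance at least $c\mu$. Its clearance is at least $c$ unless both $\sigma$ and $\sigma_s$ are $R$-degenerate.
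\end{lemma}
\begin{proof}
Let $u_s(x,y)=(\delta(x-sy),y)$ and $r=a_0/10$. The lattices $u_sL_i$ have covolume in $[a_0,1]$. We use the standard nondivergence estimate (\cite{KM}). On any interval $J$, either some nonzero vector stays shorter than $r$ throughout $J$, or the proportion of $s\in J$ for which $u_sL_i$ has a nonzero vector shorter than $\eps$ is $O(\eps)$.

Let $z_0=(x_0,y_0)\in L_2$ give a shortest vector of $u_0L_2$. Choose $J=\pm[R,2R]$ so that $sx_0y_0\le0$ on $J$. A vector shorter than $r$ throughout $J$ is shorter than $4r$ at $s=0$. There is no such vector in $L_1$. So for $90\%$ of $s\in J$ the lattice $u_sL_1$ lies in a fixed compact set, and this provides $(x_s,y_s)$. The new frame takes $(x,y)$ to $(x-s'y,\,y/y_s)$, where $s'=x_s/y_s$.

If the second alternative holds for $L_2$, then $\sigma_s$ has clearance at least $c$ after we discard another $10\%$ of $J$. Otherwise $z_0$ stays shorter than $r$ on $J$, and only its multiples can make the clearance less than $c$. By the choice of sign they satisfy $|x-s'y|\ge|x|+R|y|/2$. Both assertions about the clearance follow.
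\end{proof}

\begin{lemma}\label{lem:nondeg}
If $\sigma$ is $R$-degenerate and $R\ge(\delta\mu)^{-C}$, then the marked splitting given by Lemma~\ref{lem:turn} is not $R$-degenerate.
\end{lemma}
\begin{proof}
Work in the frame of $\sigma$. By the clearance, $L_2$ has a primitive vector $z_0=(1+\eps,y_0)$ with $\mu\le\eps\le0.1$ and $|y_0|\le R^{-1/2}$. The twisting vector $z=(x,y)$ has $0<z_0\times z<2b$, so we may take $z^*=z_0$. Thus $e=w'+(\eps,y_0)$ is primitive in $L_2'$, and
$$|e\times w'|=\eps(1+y)+O(R^{-1/2})\in[\mu/2,\ b/5].$$
If the new marked splitting were $R$-degenerate, $L_2'$ would contain a nonzero $e'=tw'+O(R^{-1/3})$ with $|t|\le1.1$. Then $|e\times e'|<b/2$, so $e'$ is a multiple of $e$. This gives $|e'\times w'|\ge\mu/2$, whereas $e'\times w'=O(bR^{-1/3})$.
\end{proof}

The second construction works near a Veech surface. Let $Y\in\vv_N$ be given in the frame of a marked splitting with weight in $[c/N,C/N]$ and clearance at least $c$. Let $W\subset H^1(Y,\text{zeroes};\R)$ consist of the classes whose absolute part is orthogonal to $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. We norm classes by their values on the sides of the normal form.

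For $\xi\in W\otimes\R^2$ with $\|\xi\|\le N^{-C}$, let $Y+\xi$ be the surface obtained by adding $\xi$ to the periods. It has a marked splitting corresponding to that of $Y$. Up to a linear map near the identity, every surface within distance $\eps\le N^{-C}$ of $Y$ has this form, with $\|\xi\|\le N^C\eps$.

\begin{lemma}\label{lem:veech}
There are a horizontal shear $u_1$ and a vertical shear $u_2$, by amounts in $[N^{-C},N^C]$, and linear maps $\Phi_1,\Phi_2$ of $W\otimes\R^2$ with $\|\Phi_i\|\le N^C$ and $(\Phi_i-I)^3=0$, such that for $\|\xi\|\le N^{-C}$:
\begin{enumerate}
\item[(i)] $u_i(Y+\xi)$ is isomorphic to $Y+\Phi_i\xi$. The two marked splittings share their tori if $i=1$, and their cylinder if $i=2$.
\item[(ii)] $\|\Phi_1\xi-\xi\|+\|\Phi_2\xi-\xi\|\ge N^{-C}\|\xi\|$.
\item[(iii)] $N^{-C}\|\xi\|\le d(Y+\xi,\vv_N)\le N^C\|\xi\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coordinates of the sides of the normal form lie in $\Q$ or $\Q(\sqrt D)$ and have height at most $N^C$. In $\hh(1,1)$ this is immediate from (\ref{eq:quantum}). In $\hh(2)$ write $v^*=(a,\alpha)$ and $z=(x,b)$. By (\ref{eq:eigen}), $\Delta=\sqrt D/(a+b)$ is a positive integer, and
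$$\alpha,\ x,\ ab-\alpha x,\ a-b\ \in\ \Delta^{-1}\Z.$$

The horizontal and vertical directions each decompose $Y$ into cylinders. Their circumferences and heights lie in $[N^{-C},N^C]$, and their moduli have rational ratios of height at most $N^C$. Again this is clear in $\hh(1,1)$. In $\hh(2)$ each direction has two cylinders, and the ratios are $ab/h^2$ and $(a-1)(b+1)/h'^2$, where $h\Z=\Z+\Z\alpha$ and $h'\Z=\Z+\Z x$.

So $Y$ has affine multitwists $\phi_1,\phi_2$ in these directions, with exponents at most $N^C$. Let $u_i=D\phi_i$ and $\Phi_i=(\phi_i^{-1})^*\otimes u_i$. Both factors are unipotent of order two, so $(\Phi_i-I)^3=0$. Statement (i) follows from stability, since $\phi_1$ fixes the slits and $\phi_2$ preserves the cylinder.

One of $\phi_1\phi_2^{\pm1}$ is pseudo-Anosov. The two eigenvalues of its derivative are simple eigenvalues on cohomology (\cite{Mc1}, Theorem~5.3), so they do not occur on $W$. Hence $\Phi_1,\Phi_2$ have no common nonzero fixed vector. The injective map $\xi\mapsto(\Phi_1\xi-\xi,\Phi_2\xi-\xi)$ has a matrix of bounded size, with entries of height at most $N^C$ in a field of degree at most $2$. Liouville's inequality, applied to a nonzero maximal minor, gives (ii).

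The upper bound in (iii) is stability. Suppose $Y'\in\vv_N$ has distance $\eps\le N^C\|\xi\|$ from $Y+\xi$. Then $Y'$ has a corresponding marked splitting. In its frame the coordinates have degree at most $2$ and height at most $N^C$, and they lie within $N^C\|\xi\|$ of those of $Y$. By Liouville's inequality they are equal to those of $Y$. So the periods of $Y'$ have no component in $W\otimes\R^2$, and $\|\xi\|\le N^C\eps$.
\end{proof}

\section{A Tree of Splittings}\label{Tree}
For a nonzero $p\in\R^2$, use
$$s_p(q)=\frac{\langle p,q\rangle}{|p|^2\,(p\times q)}=\frac{\cot\angle(p,q)}{|p|^2}$$
as a coordinate on the directions other than that of $p$. It satisfies
\begin{equation}\label{eq:diff}
 |s_p(q)-s_p(q')|=\frac{|q\times q'|}{|p\times q|\,|p\times q'|}.
\end{equation}

\begin{lemma}\label{lem:dim}
Let $0<\gamma<1/100$. Suppose the vertices of a rooted tree are vectors $p$, each with a number $R_p\le|p|^\gamma$ that is large in terms of $\gamma$. Assume:
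\begin{enumerate}
\item[(i)] Each $p$ has at least $R_p^{1-\gamma}$ children $q$. The numbers $s_p(q)$ are $1$-separated, and $R_p^{1-\gamma}\le|s_p(q)|\le R_p^{1+\gamma}$.
\item[(ii)] $|p\times q|^{\pm1}\le\min(R_p,R_q)^\gamma$ for each child $q$ of $p$.
\end{enumerate}
Then the directions along each branch converge. The components of the vertices perpendicular to the limit are nonzero and tend to $0$. The set of limits has dimension at least $\frac{1-\gamma}{(1+3\gamma)(2+3\gamma)}$.
\end{lemma}
\begin{proof}
The definition of $s_p$ gives
\begin{equation}\label{eq:growth}
 R_p^{1-2\gamma}\le|q|/|p|\le R_p^{1+3\gamma},
\end{equation}
and hence $|s_q(p)|\le R_q^\gamma$. By (\ref{eq:diff}), for any vector $e$,
$$|s_p(e)-s_p(q)|\cdot|s_q(e)-s_q(p)|=|p\times q|^{-2}.$$
So $|s_q(e)|\ge R_q^{1-\gamma}/2$ implies $|s_p(e)-s_p(q)|\le1/4$. By induction, this last inequality holds for all descendants $e$ of $q$. It follows that each branch converges, and that $p$ has perpendicular component in $(0,1/|p|]$. It also follows that two branches which separate at $p$ have limits at angle at least $|p|^{-2-3\gamma}$.

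Divide mass equally among children. By (\ref{eq:growth}), the branches through $p$ have mass $O(|p|^{-(1-\gamma)/(1+3\gamma)})$. Given an arc of length $r$ containing at least two limits, let $p$ be the last vertex common to all branches with limit in the arc. Then $r\ge|p|^{-2-3\gamma}$, and the mass distribution principle gives the bound.
\end{proof}

\begin{proposition}\label{prop:half}
If $X$ is not a Veech surface and (\ref{eq:main}) holds, then $\NE(X)$ has dimension at least $1/2$.
\end{proposition}
\begin{proof}
Put $T(N)=\log(1/\eps_X(N))$. By \cite{CM}, Corollary~4.4, $X$ has a splitting in which $w$ is parallel to no vector of $L_1$. Let $2a_0$ be the smaller of its two areas. Fix a small $\eta>0$ and put $\gamma=C_1\eta$, where $C_1$ is large compared with the constants $C$ below. None of these constants depends on $\eta$.

The splitting has markings of arbitrarily small weight $\delta_0$; we fix $\delta_0$ at the end. Apply an element of $\SL_2(\R)$ that makes $w$ horizontal, $v$ vertical, and $|w|$ large compared with all the previous choices. This does not affect dimension, and the element has norm at most $|w|^2$. Lengths of vertices are measured after this change, while $T$ still refers to the original surface.

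\emph{Branchings.} The construction runs in stages $\ell=0,1,\dots$. In stage $\ell$ we write $\delta=2^{-\ell}\delta_0$ and $N=10/\delta$. A \emph{branching} takes place at a marked splitting of weight comparable to $\delta$. It has an \emph{axis} $p\in\{w,v\}$ and a \emph{size} $R_p\le|p|^\eta$. Define the \emph{position} of a vector to be its frame coordinate along $p$ divided by its other frame coordinate.

The \emph{outcomes} of the branching are at least $R_p^{1-\gamma}$ marked splittings, of weight comparable to $\delta$, that retain the vector $p$. The positions of their other vectors are $R_p^{\gamma/2}$-separated, and have absolute values in $[N^{-C}R_p,N^CR_p]$. We continue separately from each outcome, and the axis $q$ of the next branching becomes a child of $p$. The root is the initial $w$.

We shall always have $N\le R_p^\eta$, together with the following property, in which $M=\min(R_p,R_q)$.
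\begin{enumerate}
\item[$(*)$] The next branching takes place at a marked splitting that is $M^{C\eta}$-close to the outcome, and $|p\times q|\ge M^{-C\eta}$.
\end{enumerate}
This implies the hypotheses of Lemma~\ref{lem:dim}. Hypothesis (ii) is immediate. For (i), note that by (\ref{eq:diff}), differences of $s_p$ are differences of positions divided by the weight. The position of $q$ is within $R_p^{C\eta}$ of that of the other vector of the outcome. The parent of $p$ is shorter than $p$ by induction, so both its position and its value of $s_p$ are at most $R_p^{C\eta}$ in absolute value. At the root, $v$ plays the role of the parent.

Stage $\ell$ starts at a marked splitting with weight in $[\delta/2,\delta]$. For $\ell>0$ it is $R_p^{C\eta}$-close to an outcome of the last branching, whose axis is $p$.

\emph{Step 1.} For $\ell>0$, at least one of the two slits $w,w'$ in Lemma~\ref{lem:turn} has cross product at least $R_p^{-C\eta}$ with $p$ in absolute value. Twisting if necessary, assume it is $w$. Branch with axis $w$ and size $R_w=|w|^\eta$, taking a separated subfamily of the markings in Lemma~\ref{lem:shear}. Note that $R_w\ge R_p$.

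If an outcome has clearance less than $c$, then it is $R_w$-degenerate and has clearance at least $R_w^{-C\eta}$. In that case apply Lemma~\ref{lem:turn} and branch once more in the same way. By Lemma~\ref{lem:nondeg} the new outcomes have clearance at least $c$.

We arrive at a marked splitting $\sigma$ with clearance at least $c$ and weight in $[2\delta/K,K\delta/2]$, where $K$ depends only on $a_0$. With $w$ its slit, put
$$P=|w|^{\eta^3}$$
for the rest of the stage. By (\ref{eq:growth}), each stage multiplies $\log|w|$ by at least $1+\eta/2$, while it only doubles $N$. Since the root is long, $P$ exceeds any prescribed power of $N$ in all stages.

\emph{Step 2.} If $d(X_\sigma,\vv_N)\ge P^{-2}$, go to Step 3. Otherwise write $X_\sigma$, up to a linear map near the identity, as $Y+\xi$ with $Y\in\vv_N$ and $\|\xi\|<1/P$. We apply Lemma~\ref{lem:veech} with axes $v,w,v,\dots$ in turn, keeping $Y$ fixed.

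Let $p$ be the current axis and $\Phi$ the corresponding map. The vector $\Phi^j\xi$ is a polynomial of degree at most $2$ in $j$. Let $m(R)$ be the maximum of its norm for real $j\in[0,2R]$. Let $R$ be the largest number at most $|p|^\eta$ with $m(R)\le1/P$.

Suppose first that $R\ge P^{1/\eta}$. By the elementary inequalities for quadratic polynomials, at least half of the integers $j\in[R,2R]$ satisfy
\begin{equation}\label{eq:remez}
 \|\Phi^j\xi\|\ge c\,m(R),\qquad\|\Phi^{j+1}\xi-\Phi^j\xi\|\le C\,m(R)/R.
\end{equation}
Also $m(R)\ge cR\|\Phi\xi-\xi\|$. Applying Lemma~\ref{lem:veech}(i) $j$ times gives a single move, to a marked splitting of nearly the same weight, with $\xi$ replaced by $\Phi^j\xi$.

The other vector of this marked splitting is an affine function of $j$, because it comes from the $j$th power of a multitwist. Its frame coordinate transverse to $p$ stays near $1$. So the derivative of its position in $j$ is comparable to the amount of the shear $u_i$. A separated subfamily of these $j$ therefore defines a branching of size $R_p=R$. If $R=|p|^\eta$, call this branching \emph{full} and continue with the other axis. Otherwise $m(R)=1/P$, and Step 2 ends.

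Suppose next that $R<P^{1/\eta}$. Then we do not branch. We move by the least integer $j\ge0$ with $\|\Phi^j\xi\|\ge c/P$, and Step 2 ends. Here $j\le2R+2$ and $\|\Phi^j\xi\|\le N^C/P$.

In both cases Step 2 ends with $d(X_\sigma,\vv_N)\ge P^{-2}$, by Lemma~\ref{lem:veech}(iii).

We now count the full branchings. After any branching of Step 2, (\ref{eq:remez}) shows that the new $\xi$ has $\|\Phi\xi-\xi\|\le C\|\xi\|/P$. By Lemma~\ref{lem:veech}(ii), the other map moves it by at least $N^{-C}\|\xi\|$. So each full branching after the first multiplies $\|\xi\|$ by at least $R_p^{1/2}$, while it multiplies the length of the axis by at most $R_p^2$. The first multiplies $\|\xi\|$ by at least $c$.

Let $p_0$ be the first axis of Step 2. By (\ref{eq:lip}) and Lemma~\ref{lem:veech}(iii), initially $\|\xi\|\ge\eps_X(N)|p_0|^{-C}$. Since $\|\xi\|$ stays below $1$, every axis $p$ in Step 2 satisfies
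$$\log|p|\le C\log|p_0|+4T(N).$$
Each full branching multiplies $\log|p|$ by at least $1+\eta/2$. Hence Step 2 has at most $C\eta^{-1}\log T(N)$ moves.

\emph{Step 3.} Apply Proposition~\ref{prop:lower}, with $P^2$ in place of $P$. This gives weight in $[\delta/4,\delta/2]$ and completes the stage.

Let $p$ be the axis of the last branching of the stage. Always $P\le R_p^\eta$. If Step 2 ended with a move that was not a branching, then $R_p=|p|^\eta$, so $P^{1/\eta}\le R_p^\eta$ as well. Thus the stage ends $R_p^{C\eta}$-close to an outcome, as the next stage requires. This gives $(*)$ when the next branching belongs to Step 1. When it belongs to Step 2, it takes place at the outcome itself and $|p\times q|$ is the weight, so $(*)$ holds again.

\emph{The exchange of area.} By (\ref{eq:area}) and Proposition~\ref{prop:lower}, the total area exchanged along a branch is at most
$$C\sum_{\delta=2^{-\ell}\delta_0}\Bigl(\delta^{1/20}+\eta^{-1}\delta\log T(10/\delta)\Bigr)
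 \le C\delta_0^{1/20}+\frac C\eta\sum_{N\ge10/\delta_0}\frac{\log T(N)}{N^2},$$
since $T$ is nondecreasing. By (\ref{eq:main}) we can choose $\delta_0$ so that this is less than $a_0/2$. All areas then stay above $a_0$, as we assumed.

Apply Theorem~\ref{thm:MS} to the splittings at the branchings of Step 1, undoing the switches of labels. By Lemma~\ref{lem:dim}, every branch converges to a direction in $\NE(X)$. The dimension bound of that lemma tends to $1/2$ as $\eta\to0$.
\end{proof}

\section{Liouville Directions}\label{Zero}
Rotate $X$ so that the direction under study is vertical; this does not change $\eps_X$. Let $g_t=\operatorname{diag}(e^t,e^{-t})$. In this section constants may depend on $X$ and on the direction, except in Lemma~\ref{lem:gap}, where they are absolute.

Call the direction \emph{Liouville} if for every $K$ there are arbitrarily large $t$ such that some saddle connection has length at most $1$ on $g_sX$ for all $s\in[t,Kt]$.

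\begin{lemma}\label{lem:liouville}
The Liouville directions form a set of dimension $0$.
\end{lemma}
\begin{proof}
Such a saddle connection has length $l\le e^t$ and horizontal component at most $e^{-Kt}$. So its angle with the vertical is $O(l^{-K})$. Unless the direction is that of a saddle connection, this happens for infinitely many saddle connections. There are $O(l^2)$ of length at most $l$ (\cite{M1}), so the dimension is at most $2/K$ for every $K$.
\end{proof}

Trevi\~no (\cite{T}) proved that if the vertical flow is not uniquely ergodic, then the squared length of the shortest essential closed curve on $g_tX$ is integrable over $t\ge0$. The same then holds for the shortest saddle connection, and this is what we need in $\hh(1,1)$. In $\hh(2)$ two short saddle connections need not form an admissible pair, so we need a sharper criterion.

Write $Z\in\hh(2)$ as $(y^2=F(x),\,dx/y)$ with $\deg F=5$. Let $x_0$ be the mean of the function $x$ with respect to area, and put
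$$\Theta(Z)=\Bigl|\int(x-x_0)^2\,dA\Bigr|\Big/\int|x-x_0|^2\,dA.$$
The holomorphic forms orthogonal to $\omega$ are the multiples of $(x-x_0)\omega$. So Forni's variational formula (\cite{F}, Section~2) shows that the Hodge norm of a nonzero real class $\zeta$ orthogonal to $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ satisfies
\begin{equation}\label{eq:forni}
 \Bigl|\frac d{dt}\log\|\zeta\|_{g_tZ}\Bigr|\le\Theta(g_tZ).
\end{equation}
Call a closed curve \emph{straight} if it is a regular closed geodesic or a closed saddle connection. Let $\mathcal E(Z)$ be the infimum of $1$ and the extremal lengths of the straight curves.

\begin{lemma}\label{lem:gap}
$\mathcal E(Z)\le C(1-\Theta(Z))$ for all $Z\in\hh(2)$.
\end{lemma}
\begin{proof}
Normalize $F$ to be monic, with roots forming a set of diameter $1$. Area projects to a multiple of the measure with density $1/|F|$ on the $x$-plane. Let $\lambda_1\le\lambda_2$ be the principal second moments of this measure about its barycenter. Then $1-\Theta=2\lambda_1/(\lambda_1+\lambda_2)$. The density is bounded below on a unit disc, so $\lambda_1\ge c$.

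For a root $e$, let $d_1(e)\le\dots\le d_4(e)$ be its distances to the other roots. Note that $d_4\ge1/2$. Let $e_0$ be a root minimizing $d_2$. Any two triples of roots meet, so $|e-e_0|\le2d_2(e)$. On the set of points whose nearest root is $e$, with $\rho=|x-e|$, we therefore have
$$|x-e_0|\le3\max(\rho,d_2),\qquad|F(x)|\ge c\rho\prod_{i=1}^4\max(\rho,d_i).$$
Bounding $\lambda_1+\lambda_2$ by the second moment about $e_0$, we get
\begin{align*}
\lambda_1+\lambda_2&\le C\sum_e\int_0^\infty
 \frac{\max(\rho,d_2)\,d\rho}{\max(\rho,d_1)\max(\rho,d_3)\max(\rho,d_4)}\\
&\le C(1+\log R),
\end{align*}
where $R$ is the largest of the ratios $d_2/d_1$ and $d_4/d_3$. If $R$ is bounded we are done.

Otherwise there is a round annulus of modulus $(\log R)/2\pi$ that is free of roots and encloses two or four of them. It lifts to $Z$, where its core has extremal length at most $2\pi/\log R$. One side of the annulus contains exactly two branch points, counting $\infty$. The lifted core is homotopic to the preimage of an arc joining them on that side.

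As $R\to\infty$, the rescaled differential $dx^2/F$ converges on that side to $dx^2/(x^2-1)$ or to $dx^2/(x^4(x-1))$. In these limits the two branch points are joined by the flat segment $[-1,1]$ or $[1,\infty]$. The segment persists for large $R$, and its preimage is straight. So $\mathcal E(Z)\le2\pi/\log R$.
\end{proof}

\begin{proposition}\label{prop:zero}
If the series (\ref{eq:main}) diverges, then every minimal direction in $\NUE(X)$ is Liouville.
\end{proposition}
\begin{proof}
We first define an integrable function $f$ on $[0,\infty)$ with $f(s)\le e^{2|s-t|}f(t)$. In $\hh(1,1)$, let $f(t)$ be the squared length of the shortest saddle connection on $g_tX$.

In $\hh(2)$, let $\nu$ be an invariant transverse measure for the vertical foliation that is not a multiple of $dx$. It has no atoms, by minimality. Replacing $dx$ by $dx'=dx+\nu$ and keeping $dy$ defines a surface $X'\in\hh(2)$ with the same two foliations. The density $u=dx/dx'$ is bounded, nonconstant and invariant under the vertical flow. Let $\bar u$ be its mean on $X'$.

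The class $\zeta$ of the closed form $(u-\bar u)\,dx'$ is orthogonal to $dx'$ and $dy$. It is nonzero, because a transverse measure of a minimal flow is determined by its class (\cite{K}). Its Hodge norm on $g_tX'$ is at most the $L^2$ norm of this form, which is $O(e^{-t})$. By (\ref{eq:forni}), $1-\Theta(g_tX')$ is integrable. By Lemma~\ref{lem:gap}, so is $f(t)=\mathcal E(g_tX')$.

Given $N$ and a small constant $c_0$, define the curves that are \emph{short at time $s$} as follows. In $\hh(1,1)$ they are the saddle connections of squared length less than $c_0/N$ on $g_sX$. In $\hh(2)$ they are the straight curves of $X'$ with extremal length less than $c_0/N$ on $g_sX'$. They exist whenever $f(s)<c_0/N$, and they have three properties.
\begin{enumerate}
\item[(i)] They have length at most $C\sqrt{c_0/N}$ on $g_sX$.
\item[(ii)] Any two that are short at the same time form an admissible pair. In $\hh(2)$ this holds because the square of an intersection number is at most the product of the extremal lengths.
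\item[(iii)] Both flat coordinates are monotone along them. So on every $g_tX$ their length is at most $\sqrt2$ times that of their holonomy.
\end{enumerate}

\emph{Claim. Let $K\ge2$, let $t$ be large, and suppose $4Kt\le T(N)=\log(1/\eps_X(N))$. If $f<c_0/N$ on $[t,Kt]$, then some saddle connection has length at most $1$ throughout $[t,Kt]$.}

Choose $Y\in\vv_N$ and a map $X\to Y$ whose derivative is within $2e^{-4Kt}$ of the identity. For $0\le s\le Kt$, the induced map $g_sX\to g_sY$ has derivative within $2e^{-2Kt}$ of the identity. By (iii), the holonomies of any short curve on $g_sX$ and $g_sY$ have lengths within a factor $2$ of each other, for all these $s$.

By (i), (ii) and (\ref{eq:quantum}), curves that are short at the same time have parallel holonomy on $Y$, provided $c_0$ is small. Being short is an open condition on $s$. So all the curves that are short somewhere in $[t,Kt]$ have holonomy on $Y$ parallel to one vector $e$.

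Take a curve that is short at a time where $|g_se|$ is largest in $[t,Kt]$. It has length at most $1$ on $g_sX$ throughout the interval. So does any saddle connection in a geodesic representative. This proves the claim.

Now suppose the direction is not Liouville, and choose $K\ge2$ for which the defining condition fails. Since (\ref{eq:main}) diverges, $T$ is unbounded. Let $N_j$ be the least integer with $T(N_j)\ge4K^{j+1}$. By the claim, for large $j$ we have $f\ge c_0/N_j$ somewhere in $[K^j,K^{j+1}]$. The integral of $f$ over this interval is then at least $c/N_j$. Hence $\sum1/N_j<\infty$, and so
$$\sum_N\frac{\#\{j:N_j\le N\}}{N^2}\le2\sum_j\frac1{N_j}<\infty.$$
But $\#\{j:N_j\le N\}\ge\log T(N)/\log K-C$. So (\ref{eq:main}) converges, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the series converges, combine Proposition~\ref{prop:half} with Masur's upper bound. If it diverges, combine Proposition~\ref{prop:zero} with Lemma~\ref{lem:liouville}, and recall that only countably many directions are not minimal.
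\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\alpha$ be the given ratio. By (\ref{eq:quantum}), on a surface of $\vv_N$ near $X$ the corresponding ratio is a fraction with denominator at most $CN$. So $\eps_X(N)\ge c\,q_{k+1}^{-2}$ whenever $q_k\le CN<q_{k+1}$. Thus (\ref{eq:PM}) implies (\ref{eq:main}).

If all such ratios were rational, $X$ would be a Veech surface. In $\hh(1,1)$ its relative periods would generate a lattice. In $\hh(2)$ it would satisfy (\ref{eq:eigen}), because the admissible pairs span the kernel of the intersection form on $\bigwedge^2H_1(X;\Q)$. So if the periods are algebraic, some ratio is an algebraic irrational. It satisfies (\ref{eq:PM}) by Liouville's inequality.

Finally, square-tiled surfaces and their linear images are dense in each stratum. So the surfaces with $\eps_X(N)<\exp(-\exp N^2)$ for infinitely many $N$ form a residual set, and on this set (\ref{eq:main}) diverges.
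\end{proof}

\end{document}
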